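\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Log-Concave Density Estimation\\ in High Dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine what the log-concave maximum likelihood estimator (MLE) of $n$ random points in $\RR^d$ computes when $d$ is large. For every log-concave sampling density, the MLE is close to a deterministic density, defined by maximizing the entropy of a conditional mean under an information constraint $\log n$. The error is $O(\log d)$ in Bhattacharyya distance when $n$ is exponential in $d$, and it tends to zero in total variation once $n^{1/d}\gg\log d$. For product densities, the description reduces to a one-dimensional problem of rate--distortion type. For elliptical densities, the MLE contracts the truth by the factor $\sqrt{1-n^{-2/d}}$. If $n^{2/d}\ll\sqrt d$, then the MLE is asymptotically singular to the truth, whatever the log-concave density. This threshold is sharp for Gaussians, and we find the exact shape of the transition.
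\end{abstract}

\section{Introduction}

Let $X_1,\ldots,X_n$ be independent random points in $\RR^d$, where $n>d$, drawn from a distribution $P$ whose density $f$ is log-concave. We write $P_n=\frac1n\sum_i\delta_{X_i}$ for the empirical measure. The {\em log-concave MLE} is the solution $\hat f$ of the following problem:
\begin{equation}\label{eq:mle}
\hbox{Maximize $\,\frac1n\sum_{i=1}^n\log g(X_i)\,$ over all log-concave densities $g$ on $\RR^d$.}
\end{equation}
By a theorem of Cule, Samworth and Stewart \cite{CSS}, the solution is unique, and $\log\hat f$ is a piecewise linear tent function over the convex hull of the sample. Robeva, Sturmfels and Uhler \cite{RSU} recast (\ref{eq:mle}) as linear optimization over a convex set, the Samworth body, and they related that set to secondary polytopes. They single out random points with unit weights as the case that matters in statistics \cite[\S4]{RSU}. They explore it by simulation for six points in the plane, and they prove that the tent is flat when $n=d+2$.

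The statistical theory of $\hat f$ has been developed mostly for fixed $d$. Following Kim and Samworth \cite{KS} and Carpenter et al.~\cite{CDSS}, Kur, Dagan and Rakhlin \cite{KDR} bounded the squared Hellinger risk by $C_d\,n^{-2/(d+1)}\log n$ for $d\ge4$. They also showed that every estimator needs exponentially many samples in the worst case. Volume thresholds for random polytopes \cite{BKT,DFM} give necessary conditions for the consistency of $\hat f$, and it is known that $\hat f$ has smaller covariance than the sample \cite{DSS}. These results do not say what $\hat f$ is when $d$ is large.

\begin{example}\label{ex:intro}
Draw $n=2^d$ points from the standard Gaussian on $\RR^d$. The sample mean and sample covariance are exponentially close to their true values. Nevertheless, we shall see that the marginal of $\hat f$ on the first coordinate converges to $N(0,3/4)$ as $d\to\infty$. The estimator becomes consistent in total variation only when $n^{1/d}$ grows faster than $d^{1/4}$.
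\end{example}

The purpose of this paper is to describe $\hat f$ in high dimensions for every log-concave $f$. A parametric precedent is the theory of Sur and Cand\`es \cite{SC} for logistic regression.

We write $\mu\preceq\nu$ for the {\em convex order}, which means that $\int\psi\,d\mu\le\int\psi\,d\nu$ for all convex $\psi$. A {\em martingale pair} is a pair $(Y,X)$ of integrable random vectors in $\RR^d$ with $\EE[X\mid Y]=Y$. It has {\em rate} $R$ if, almost surely,
\begin{equation}\label{eq:rate}
\PP(X\in A\mid Y)\,\le\,e^R\,P(A)\qquad\hbox{for all Borel sets $A$.}
\end{equation}
A density is {\em $R$-admissible} if it is the law of $Y$ in a martingale pair of rate $R$ with $X\preceq P$. Let $h(q)=-\int q\log q$ be the entropy. For $R>0$ we consider the convex program
\begin{equation}\label{eq:program}
\hbox{Maximize $\,h(q)\,$ over all $R$-admissible densities $q$.}
\end{equation}
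It has a unique solution $f_R$, which is log-concave. We denote the optimal value by $F(R)$. No sample appears in (\ref{eq:program}). Geometrically, (\ref{eq:rate}) places $Y$ in a zonoid region of $P$, in the sense of Koshevoy and Mosler \cite{KoM}, and this region replaces the random convex hull.

We compare densities by the {\em Bhattacharyya distance} $B(g,g')=-\log\int\sqrt{gg'}$. It controls total variation at both ends of the scale, since $\TV^2\le2B$ and $1-\TV\ge\frac12e^{-2B}$. Our main result says that (\ref{eq:program}), with $R=\log n$, predicts both the solution of (\ref{eq:mle}) and its optimal value, which equals $-h(\hat f)$.

\begin{theorem}\label{thm:main}
There are absolute constants $C$ and $d_0$ such that, for all $d\ge d_0$, all $n\ge d^{300}$ and every log-concave density $f$ on $\RR^d$,
$$\EE\,\bigl|h(\hat f)-F(\log n)\bigr|\,+\,\EE\min\bigl\{B(\hat f,f_{\log n}),\,d\bigr\}\,\le\,C\eps,
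\qquad\hbox{where}\quad \eps=\frac{\log d}{n^{1/d}-1}+\frac1d .$$
In particular, $\TV(\hat f,f_{\log n})\to0$ in probability, uniformly in $f$, if $d\to\infty$ and $n^{1/d}/\log d\to\infty$.
\end{theorem}

The natural scale of both quantities is $d$. The error $\eps$ is $o(d)$ for all superpolynomial $n$, and it is $O(\log d)$ for exponential $n$. The truncation at $d$ is needed because the two supports can be disjoint for exceptional samples. We have not optimized the exponent $300$.

The paper is organized as follows. Section 2 reviews the convex order and studies the function $F$. Theorem \ref{thm:main} is proved in Section 3. For the upper bound on $h(\hat f)$ we average the Knothe map of $\hat f$ over all samples. For the lower bound we transfer a martingale pair from $P$ to $P_n$.

In Section 4 we show that (\ref{eq:rate}) can be replaced by a bound on mutual information, at the cost of $O(\log d)$. For product densities this reduces (\ref{eq:program}) to a problem on the real line, whose solution is the limit of the marginals of $\hat f$.

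Section 5 concerns consistency. Theorem \ref{thm:elliptical} states that the MLE contracts every elliptical density by $\sqrt{1-n^{-2/d}}$. This gives the exact limit of $\TV(\hat f,f)$ for Gaussians and ellipsoids. Theorem \ref{thm:singular} states that $\TV(\hat f,f)\to1$ for {\em every} log-concave $f$ when $n^{2/d}=o(\sqrt d)$. Thus, in the range $\log d\ll n^{1/d}\ll d^{1/4}$, the MLE is always asymptotically deterministic, and always asymptotically singular to the truth. Sections 3 and 5 end with open problems.

\section{Convex Order and Entropy}

We begin with conventions and standard facts. The letters $C,c$ denote positive absolute constants. Throughout we set $s=50\log d$. Whenever $s$ or $\eps$ appears, we assume $d\ge d_0$ and $n\ge d^{300}$. We do not distinguish in notation between a random vector, its law and its density. Log-concave densities are taken upper semicontinuous. All our constructions commute with affine maps, so we may assume that $f$ is {\em isotropic}, with mean $0$ and covariance $I$.

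Let $D$ denote relative entropy. By Jensen's inequality, any three densities satisfy
\begin{equation}\label{eq:BD}
2B(g,g')\,\le\,D(p\|g)+D(p\|g'),\qquad\hbox{with equality for $p\propto\sqrt{gg'}$.}
\end{equation}
If $g$ is log-concave then $\sqrt{g(x_0)g(x)}\le g(\frac{x_0+x}2)$. Integrating over $x$, we find that the nonnegative variable $W=\log(\|g\|_\infty/g(Z))$, where $Z\sim g$, satisfies
\begin{equation}\label{eq:W}
\EE\, e^{W/2}\le2^d,\qquad\hbox{hence}\qquad \EE W=h(g)+\log\|g\|_\infty\le2d\quad\hbox{and}\quad\EE W^2\le Cd^2 .
\end{equation}
A one-dimensional marginal of an isotropic log-concave law has density at most $1$, and it gives mass at least $1/e$ to the positive half-line \cite[\S5]{LoV}. Finally, a random variable $J\in\{0,1,2,\ldots\}$ with $\EE J\le m$ has at most the entropy of the geometric law with mean $m$, so
\begin{equation}\label{eq:HJ}
H(J)\,\le\,\log(1+m)+m\log(1+1/m)\,\le\,\min\{2\sqrt m,\ 1+\log(1+m)\}.
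\end{equation}

Strassen's theorem \cite{Str} says that $\mu\preceq\nu$ if and only if there is a martingale pair with $Y\sim\mu$ and $X\sim\nu$. The pair can be chosen to depend measurably on a parameter \cite{LeV}. We also use the log-concave projection of D\"umbgen, Samworth and Schuhmacher \cite[Theorem 2.2 and Remark 2.3]{DSS}: if $Q$ has a finite mean and is not supported on a hyperplane, then a unique log-concave density $Q^*$ maximizes $g\mapsto\int\log g\,dQ$, and $Q^*\preceq Q$. Differentiating along the family $g\propto(Q^*)^t$ at $t=1$ gives
\begin{equation}\label{eq:proj}
h(Q^*)=-\int\log Q^*\,dQ .
\end{equation}
In particular, $h(Q^*)\ge h(Q)$ if $Q$ has a density. The MLE is $\hat f=P_n^*$. The following is a form of the entropy duality of Koenker and Mizera \cite{KM}.

\begin{proposition}\label{prop:dual}
The MLE maximizes entropy among all densities $q\preceq P_n$.
\end{proposition}

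\begin{proof}
The function $-\log\hat f$ is convex and lower semicontinuous. Hence
$h(q)\le-\int q\log\hat f\le-\int\log\hat f\,dP_n=h(\hat f)$.
\end{proof}

\begin{proposition}\label{prop:exist}
Let $R>0$. Every density that lies below an $R$-admissible one in convex order is $R$-admissible. Problem (\ref{eq:program}) has a unique solution $f_R$. It is log-concave, we have $-\infty<F(R)\le h(f)$, and
\begin{equation}\label{eq:pyth}
D(q\|f_R)\,\le\,F(R)-h(q)\qquad\hbox{for all $R$-admissible $q$.}
\end{equation}
\end{proposition}

\begin{proof}
Let $(Y,X)$ have rate $R$ and let $Y'\preceq Y$. Strassen's theorem gives a Markov martingale $Y',Y,X$, and then $(Y',X)$ has rate $R$. This proves the first claim.

Assume that $f$ is isotropic. By truncating the identity map and renormalizing, we find a bounded $b:\RR^d\to\RR^d$ with $\int b\,dP=0$ and $\int xb(x)^T\,dP=I$. Let $Y$ be uniform on a small ball around $0$, and let $X$ have conditional law $(1+b(x)\cdot Y)P(dx)$. This pair shows $F(R)>-\infty$. Every admissible $q$ satisfies $q\preceq P$, so $h(q)\le-\int q\log f\le h(f)$.

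In terms of the joint law $\pi$ of $(Y,X)$ and the law $Q$ of $Y$, condition (\ref{eq:rate}) reads $\pi\le e^R\,Q\otimes P$. The martingale laws $\pi$ with this property and $X\preceq P$ form a convex set. Their fourth moments are bounded, so the set is weakly compact. On it, the function
$$h(Q)=\tfrac d2\log(2\pi)+\tfrac12\textstyle\int|y|^2dQ-D(Q\|N(0,I))$$
is upper semicontinuous. So a maximizer $f_R$ exists.

For (\ref{eq:pyth}) we follow Csisz\'ar \cite{Csi}. Let $h(q)$ be finite and put $q_t=(1-t)f_R+tq$. Then
$$F(R)\,\ge\,h(q_t)\,\ge\,(1-t)F(R)+t\,h(q)+t\,D(q\|q_t).$$
Hence $D(q\|q_t)\le F(R)-h(q)$, and (\ref{eq:pyth}) follows by lower semicontinuity as $t\to0$. It implies uniqueness. The projection $(f_R)^*$ is admissible and has entropy at least $F(R)$, so it equals $f_R$.
\end{proof}

Our main technical tool is a way of averaging densities. The {\em Knothe map} $T:(0,1)^d\to\RR^d$ of a density $\mu$ is defined recursively: $T^k(u_1,\ldots,u_k)$ is the $u_k$-quantile of the conditional law of $x_k$, given $x_j=T^j(u)$ for $j<k$. Thus $T^k$ increases in $u_k$, and $\partial_kT^k>0$ almost everywhere. Conversely, a triangular map with these two properties is injective off a null set, and it sends the uniform law to a density $\mu$ with
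\begin{equation}\label{eq:jac}
\mu(T(u))\prod_{k=1}^d\partial_kT^k(u)=1\qquad\hbox{for almost all $u$.}
\end{equation}
This is the change of variables for monotone functions, applied one coordinate at a time.

Let $(\mu_\zeta)$ be a measurable family of densities with a random index $\zeta$, whose mixture $\EE\mu_\zeta$ has finite second moments. Let $T_\zeta$ be their Knothe maps, and let $U$ be uniform on $(0,1)^d$ and independent of $\zeta$. We put $\bar T=\EE\,T_\zeta$, and we call the law $\bar\mu$ of $\bar T(U)$ the {\em barycenter} of the family. The next lemma is the triangular version of displacement convexity, as in McCann \cite{McC} and Agueh and Carlier \cite{AC}.

\begin{lemma}\label{lem:bary}
The barycenter has a density, $\bar\mu\preceq\EE\mu_\zeta$, and $h(\bar\mu)\ge\EE\,h(\mu_\zeta)$. If $\mu_\zeta\le e^{R_\zeta}f$ for all $\zeta$, and $\EE R_\zeta<\infty$, then $\bar\mu\le e^{\EE R_\zeta}f$.
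\end{lemma}

\begin{proof}
The convex order holds because $\bar T(U)=\EE[T_\zeta(U)\mid U]$. The map $\bar T$ is triangular and increasing, and Fatou's lemma gives $\partial_k\bar T^k\ge\EE\,\partial_kT_\zeta^k>0$ almost everywhere. By (\ref{eq:jac}) and concavity of the logarithm,
$$\log\bar\mu(\bar T(u))\,\le\,\EE\log\mu_\zeta(T_\zeta(u))\qquad\hbox{for almost all $u$.}$$
Integration over $u$ gives the entropy bound. If $\mu_\zeta\le e^{R_\zeta}f$, then the right side is at most $\EE R_\zeta+\log f(\bar T(u))$, since $\log f$ is concave.
\end{proof}

\begin{lemma}\label{lem:pairs}
Let $(Y_\zeta,X_\zeta)$ be countably many martingale pairs, of rates $R_\zeta$ with $0<\EE R_\zeta<\infty$. Suppose that each $Y_\zeta$ has a density, and that the mixture of the laws of the $X_\zeta$ is $\preceq P$. Then $F(\EE R_\zeta)\ge\EE\,h(Y_\zeta)$. In particular, the nondecreasing function $F$ is concave.
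\end{lemma}

\begin{proof}
Let $T_\zeta$ be the Knothe map of $Y_\zeta$, and let $K^\zeta_y$ be the law of $X_\zeta$ given $Y_\zeta=y$. Put $Y=\bar T(U)$. Given $U=u$, draw $X$ from the barycenter of the family $(K^\zeta_{T_\zeta(u)})$. By Lemma \ref{lem:bary}, this barycenter is at most $e^{\EE R_\zeta}P$, and it lies below the mixture of the family in convex order. In particular its mean is $\bar T(u)$. So $(Y,X)$ is a martingale pair of rate $\EE R_\zeta$ with $X\preceq P$. The same lemma gives $h(Y)\ge\EE\,h(Y_\zeta)$.
\end{proof}

\begin{lemma}\label{lem:dilate}
The following inequalities hold in every dimension $d\ge1$.
\begin{enumerate}
\item[(a)] $F(tR)\ge F(R)+d\log t$ for $0<t<1$.
\item[(b)] Let $0<\delta<1$, $t>0$ and $m=3\cdot2^de^{-t/2}$. Then
$$F\bigl(d\log(1/\delta)+t+m\bigr)\,\ge\,h(f)+d\log(1-\delta)-2\sqrt m .$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $P$ has mean zero. For (a), take a pair $(Y,X)$ of rate $R$ with $X\preceq P$, and let $K_y$ be its conditional laws. Given $Y$, draw $X'$ from the barycenter of $K_Y$ and $P$ with weights $t$ and $1-t$. Then $(tY,X')$ is a martingale pair of rate $tR$, and $X'\preceq P$.

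For (b), let $Z,Z'\sim P$ be independent. Put $Y=(1-\delta)Z$ and $X=Y+\delta Z'$, so that $X\preceq P$. Given $Z=z$, the density of $X$ at $x=(1-\delta)z+\delta z'$ is $\delta^{-d}f(z')$. Since $f(x)\ge f(z)^{1-\delta}f(z')^\delta$, this is at most $\delta^{-d}e^Wf(x)$, where $W=\log(\|f\|_\infty/f(z))$. The integer $J=\lceil(W-t)_+\rceil$ is a function of $Y$, and $\EE J=\sum_{i\ge0}\PP(W>t+i)\le m$ by (\ref{eq:W}). Conditionally on $J$, the pair has rate $d\log(1/\delta)+t+J$. Now apply Lemma \ref{lem:pairs} with $\zeta=J$, and use $h(Y\mid J)=h(Y)-H(J)$ together with (\ref{eq:HJ}).
\end{proof}

We close this section by showing that $F$ is insensitive to polynomial factors in $n$.

\begin{proposition}\label{prop:slope}
We have $F(\log n)-F(\log n-s)\le C\eps$.
\end{proposition}

\begin{proof}
Put $R=\log n$. If $R\le7d$, then Lemma \ref{lem:dilate}(a) bounds the difference by $2ds/R\le C\eps$. If $R>7d$, then Lemma \ref{lem:dilate}(b) with $t=4d$ and $\delta=e^{6-R/d}$ gives
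\begin{equation}\label{eq:highrate}
h(f)-F(R-d)\,\le\,2d\,e^{6-R/d}+2e^{-d/2}.
\end{equation}
Since $F$ is concave and $s\le d$, we get $F(R)-F(R-s)\le\frac sd\bigl(h(f)-F(R-d)\bigr)\le C\eps$.
\end{proof}

\section{The Estimator Has a Deterministic Equivalent}

Our goal in this section is to prove Theorem \ref{thm:main}. One of the two entropy bounds holds with no error term.

\begin{proposition}\label{prop:upper}
For all $n>d$, we have $\,\EE\,h(\hat f)\le F(\log n)$.
\end{proposition}

\begin{proof}
Let $S=(X_1,\ldots,X_n)$, and let $T_S$ be the Knothe map of $\hat f$. Since $\hat f\preceq P_n$, there is a martingale kernel $\kappa_S(y,\cdot)$ that carries $\hat f$ to $P_n$. Take $U$ uniform on $(0,1)^d$ and independent of $S$, and draw $X$ from $\kappa_S(T_S(U),\cdot)$.

Given $S$, the point $X$ has law $P_n$, so unconditionally $X\sim P$. Given $U$, the sample still has law $P^{\otimes n}$, and $X$ is one of its points. Therefore
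$$\PP(X\in A\mid U)\,\le\,\sum_{i=1}^n\PP(X_i\in A)\,=\,nP(A).$$
It follows that $Y=\EE[X\mid U]$ and $X$ form a martingale pair of rate $\log n$. But $Y=\EE[T_S(U)\mid U]$, so its law is the barycenter of the densities $\hat f$, indexed by $S$. Lemma \ref{lem:bary} gives $F(\log n)\ge h(Y)\ge\EE\,h(\hat f)$.
\end{proof}

The converse direction starts from the soft covering construction of Wyner \cite{Wyn} and Han and Verd\'u \cite{HV}. That construction gives weights on the sample whose mean is approximately correct. We make the mean exact by adding one point near the origin, and we then test the tent function against these weights.

\begin{proposition}\label{prop:lower}
Let $q$ be a $(\log n-s)$-admissible density of finite entropy, and put $\Delta=F(\log n)-h(q)$. Then, for every log-concave density $g$,
$$\EE\,\bigl|h(\hat f)-F(\log n)\bigr|\le2\Delta+\frac Cd
\qquad\hbox{and}\qquad
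\EE\min\{B(\hat f,g),d\}\le\Delta+D(q\|g)+\frac Cd .$$
\end{proposition}

\begin{proof}
Assume that $f$ is isotropic. Replacing $q$ by its projection $q^*\preceq q$ preserves admissibility, does not decrease $h(q)$, and does not increase $-\int q\log g$. So we may assume that $q$ is log-concave. Let $Q$ be its law, which has mean zero. Put $\delta=d^{-25}$ and $\tau=d^{-2}$.

\smallskip\noindent
{\em Step 1: a pair with marginal $P$.}
Let $(Y,X')$ be a pair that witnesses admissibility. Let $M$ be a martingale kernel that carries the law of $X'$ to $P$, defined on all of $\RR^d$, and draw $X$ from $M(X',\cdot)$. Then $(Y,X)$ is a martingale pair with $X\sim P$. The law of $(X,Y)$ is at most $n\delta^2\,\nu\otimes Q$, where $\nu=PM$ is a probability measure. Since $X\sim P$, we may discard the part of $\nu$ that is singular to $P$. So $(X,Y)$ has a density $r$ with respect to $P\otimes Q$, and $r(x,y)\le n\delta^2a(x)$ for some $a\ge0$ with $\int a\,dP\le1$. Writing $\xi(x)=(1,x)\in\RR^{d+1}$, we have almost everywhere
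\begin{equation}\label{eq:marg}
\int r(x,y)\,Q(dy)=1\qquad\hbox{and}\qquad\int r(x,y)\,\xi(x)\,P(dx)=\xi(y).
\end{equation}

\noindent
{\em Step 2: weights on the sample.}
Define
$$w_i(y)=\frac1n\,r(X_i,y)\,\mathbf 1\{a(X_i)\le1/\delta\}
\qquad\hbox{and}\qquad
e(y)=\Bigl|\sum_{i=1}^nw_i(y)\,\xi(X_i)-\xi(y)\Bigr| .$$
Note that $w_i\le\delta$ and $P(a>1/\delta)\le\delta$. By (\ref{eq:marg}), the variance of the sum, integrated against $Q$, is at most $\delta\int|\xi|^2dP=\delta(d+1)$. The integrated norm of its bias is at most $\int_{a>1/\delta}|\xi|\,dP\le\sqrt{\delta(d+1)}$. Hence $\EE\int e\,dQ\le2\sqrt{\delta(d+1)}$.

Let $G=\{y:e(y)\le\tau/20\}$ and $\eta=1-Q(G)$. Markov's inequality gives $\EE\eta\le Cd^{-10}$. Let $\mathcal E$ be the event that $\eta\le d^{-4}$ and that $P_n(H)\ge1/5$ for every open halfspace $H$ whose boundary meets the ball $\{|z|\le1/10\}$. Each such halfspace has $P(H)\ge1/e-1/10>1/4$. The Vapnik--Chervonenkis bound $\EE\sup_H|P_n(H)-P(H)|\le C\sqrt{d/n}$ now shows that
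$$\PP(\mathcal E^c)\,\le\,Cd^{-6}.$$

\noindent
{\em Step 3: testing the tent.}
We work on $\mathcal E$. The function $u=\log\|\hat f\|_\infty-\log\hat f$ is convex and nonnegative. By (\ref{eq:proj}) and (\ref{eq:W}),
$$m:=\int u\,dP_n\,=\,h(\hat f)+\log\|\hat f\|_\infty\,\le\,2d .$$
Let $|z|\le1/10$. The convex set $\{u<u(z)\}$ misses $z$, so $u\ge u(z)$ on an open halfspace with $z$ in its boundary. Hence $u(z)\le5m\le10d$.

For $y\in G$, the number $\lambda=1-(1-\tau)\sum_iw_i(y)$ lies in $[\tau/2,2\tau]$. Therefore the point $z=(1-\tau)\lambda^{-1}\bigl(y-\sum_iw_i(y)X_i\bigr)$ has norm at most $1/10$. We obtain the convex combination
$$(1-\tau)y\,=\,\sum_{i=1}^n(1-\tau)w_i(y)X_i+\lambda z .$$
It gives $u((1-\tau)y)\le\sum_iw_i(y)u(X_i)+20/d$. By (\ref{eq:marg}) we have $\int w_i\,dQ\le1/n$, so
\begin{equation}\label{eq:test}
\int_Gu((1-\tau)y)\,Q(dy)\,\le\,m+20/d .
\end{equation}

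\noindent
{\em Step 4: a density close to both $\hat f$ and $g$.}
Still on $\mathcal E$, regard the sample as fixed and let $Y\sim Q$. Let $q_\tau$ be the density of $(1-\tau)Y$, and let $p$ be its conditional density given $Y\in G$. With $W=\log(\|q\|_\infty/q(Y))$, the bounds (\ref{eq:W}) give $\EE[W\mid Y\in G]\ge\EE W-\sqrt{\eta\,\EE W^2}\ge\EE W-C/d$. Consequently
$$h(p)=\EE[W\mid Y\in G]-\log\|q\|_\infty+d\log(1-\tau)+\log(1-\eta)\,\ge\,h(q)-C/d .$$
By (\ref{eq:test}) we have $\int pu\le m+C/d$. So, for an absolute constant $C_1$,
\begin{equation}\label{eq:Z}
D(p\|\hat f)\,=\,-h(p)-\log\|\hat f\|_\infty+\int pu\,\,\le\,\,Z:=h(\hat f)-h(q)+C_1/d .
\end{equation}
Next, $q_\tau\preceq q$ implies $D(q_\tau\|g)\le D(q\|g)+2/d$. By the log-sum inequality, the complement of $(1-\tau)G$ contributes at least $\eta\log\eta\ge-\sqrt\eta$ to $D(q_\tau\|g)$. Thus
\begin{equation}\label{eq:pg}
D(p\|g)\,\le\,\frac{D(q_\tau\|g)+\sqrt\eta}{1-\eta}-\log(1-\eta)\,\le\,2D(q\|g)+C/d .
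\end{equation}

\noindent
{\em Step 5: taking expectations.}
The variable $Z$ is defined for all samples, and $Z\ge0$ on $\mathcal E$. We need a crude lower bound off $\mathcal E$. The uniform law on a simplex lies below the uniform law on its vertices in convex order. So the mixture of the uniform laws on all $d$-simplices $\sigma$ spanned by the sample is $\preceq P_n$. By Proposition \ref{prop:dual} and concavity of entropy, $h(\hat f)$ is at least the average of $\log\mathrm{vol}(\sigma)$.

Now $d!\,\mathrm{vol}(\sigma)$ is a product of $d$ distances, each from a vertex to the affine span of the preceding ones. Each distance is below $t$ with probability at most $2t$, because marginal densities are bounded by $1$. Also $h(q)\le\frac d2\log(2\pi e)$. It follows that the negative part $Z_-$ satisfies $(\EE Z_-^2)^{1/2}\le Cd^2$. By Cauchy--Schwarz, $\EE Z_-\le Cd^2\,\PP(\mathcal E^c)^{1/2}\le C/d$.

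Proposition \ref{prop:upper} now gives $\EE|Z|=\EE Z+2\EE Z_-\le\Delta+C/d$. This implies the first claim. On $\mathcal E$, the inequalities (\ref{eq:BD}), (\ref{eq:Z}) and (\ref{eq:pg}) give $B(\hat f,g)\le Z/2+D(q\|g)+C/d$. The event $\mathcal E^c$ contributes at most $d\,\PP(\mathcal E^c)$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:lower} with $q=f_{\log n-s}$ and $g=f_{\log n}$. We have $D(q\|g)\le\Delta$ by (\ref{eq:pyth}), and $\Delta\le C\eps$ by Proposition \ref{prop:slope}.
\end{proof}

For exponential $n$, the theorem bounds the overlap of $\hat f$ and $f_{\log n}$ from below by a power of $1/d$. It does not give convergence in total variation there.

\begin{problem}
Fix $\alpha>0$ and let $n\ge e^{\alpha d}$. Is $\TV(\hat f,\EE\hat f)$ small for every log-concave $f$, when $d$ is large?
\end{problem}

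\section{Product Densities}

The constraint (\ref{eq:rate}) is a worst-case bound on the information that $Y$ carries about $X$. We now replace it by a bound on the mutual information $I(X;Y)$:
\begin{equation}\label{eq:shannon}
\hbox{Maximize $\,h(Y)\,$ over martingale pairs $(Y,X)$ with $X\sim P$ and $I(X;Y)\le R$.}
\end{equation}
Let $G(R)$ be the optimal value. A pair of rate $R$ has mutual information at most $R$. By Strassen's theorem and data processing, every $R$-admissible density is therefore feasible in (\ref{eq:shannon}). So $F(R)\le G(R)\le h(f)$.

Mutual information is lower semicontinuous, and it is convex in the joint law when the law of $X$ is fixed. The proof of Proposition \ref{prop:exist} thus applies to (\ref{eq:shannon}). It shows that the optimal law $g_R$ of $Y$ is unique and log-concave, and that $D(q\|g_R)\le G(R)-h(q)$ for every feasible $q$.

\begin{theorem}\label{thm:shannon}
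For every log-concave $f$ and every $R\in[\log n-1,\log n]$,
$$\EE\,\bigl|h(\hat f)-G(R)\bigr|+\EE\min\{B(\hat f,g_R),d\}\,\le\,C(\eps+\log d).$$
\end{theorem}

\begin{proof}
Put $\ell=\log n$. It suffices to prove
\begin{equation}\label{eq:GF}
G(\ell)\,\le\,F(\ell)+C(\eps+\log d).
\end{equation}
Indeed, $q=f_{\ell-s}$ is feasible for (\ref{eq:shannon}), so $F(\ell-s)\le G(R)\le G(\ell)$ and $D(q\|g_R)\le G(\ell)-F(\ell-s)$. The theorem then follows from Propositions \ref{prop:slope} and \ref{prop:lower}. For $\ell>d^2$, inequality (\ref{eq:GF}) follows from (\ref{eq:highrate}). So let $\ell\le d^2$.

Take an optimal pair $(Y,X)$ for $G(\ell)$, and let $r$ be its density with respect to the product of the marginals. We slice according to the value of $L=\lceil(\log r(X,Y))_+\rceil$. The negative part of $\log r(X,Y)$ has mean at most $1/e$, so $\EE L\le\ell+2$. Put $p_k(y)=\PP(L=k\mid Y=y)$. The law of $X$ given $Y=y$ and $L=k$ is at most $e^kP/p_k(y)$.

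Given $Y=y$, draw $\bar X$ from the barycenter of these laws, with weights $p_k(y)$. By Lemma \ref{lem:bary}, $(Y,\bar X)$ is a martingale pair with $\bar X\preceq P$. Its conditional laws are at most $e^{\rho(y)}P$, where $\rho(y)=\sum_kp_k(y)(k-\log p_k(y))$. Put $J=\lceil\rho(Y)\rceil$. By (\ref{eq:HJ}),
$$\EE J\,\le\,1+\EE L+H(L\mid Y)\,\le\,\ell+4+\log(\ell+3)\,\le\,\ell+s .$$
Conditionally on $J$, the pair has rate $J$. Lemma \ref{lem:pairs} gives
$$F(\ell+s)\,\ge\,h(Y)-H(J)\,\ge\,G(\ell)-C\log d .$$
Finally, $F(\ell+s)-F(\ell)\le F(\ell)-F(\ell-s)\le C\eps$ by concavity. This proves (\ref{eq:GF}).
\end{proof}

The advantage of (\ref{eq:shannon}) is that it tensorizes, as Shannon's rate--distortion function does. Let $p$ be a log-concave density on $\RR$, and let $\alpha>0$. We write $G_p(\alpha)$ and $p_\alpha$ for the value and the solution of (\ref{eq:shannon}) for $p$, at $R=\alpha$. Note that $p_\alpha\ne p$, since equal variances in a martingale pair force $X=Y$ and $I(X;Y)=\infty$.

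\begin{theorem}\label{thm:product}
Let $f=p^{\otimes d}$ and $n=\lceil e^{\alpha d}\rceil$, with $p$ and $\alpha$ fixed. For large $d$,
$$\EE\,\bigl|h(\hat f)-d\,G_p(\alpha)\bigr|+\EE\min\{B(\hat f,p_\alpha^{\otimes d}),d\}\,\le\,C(1+1/\alpha)\log d .$$
For each fixed $k$, the marginal of $\hat f$ on the first $k$ coordinates converges to $p_\alpha^{\otimes k}$ in total variation, in probability.
\end{theorem}

\begin{proof}
We first check that $G_p$ is concave. Take two feasible pairs, indexed by a random $\zeta$, and use the notation of Lemma \ref{lem:pairs}. Put $Y=\bar T(U)$ and draw $X$ from $K^\zeta_{T_\zeta(U)}$. This is a martingale pair with $X\sim p$ and $h(Y)\ge\EE\,h(Y_\zeta)$. Convexity of relative entropy gives $I(X;Y)\le I(X;U)\le\EE\,I(X_\zeta;Y_\zeta)$, as required.

Now let $(Y,X)$ be feasible for $p^{\otimes d}$ at $R=\alpha d$. Its coordinates $(Y^j,X^j)$ are martingale pairs. The numbers $R_j=I(X^j;Y^j)$ sum to at most $\alpha d$, because the $X^j$ are independent. So
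$$h(Y)\,\le\,\sum_jh(Y^j)\,\le\,\sum_jG_p(R_j)\,\le\,d\,G_p(\alpha).$$
The product of optimal pairs attains equality. Hence $g_{\alpha d}=p_\alpha^{\otimes d}$, and Theorem \ref{thm:shannon} gives the first claim.

For the marginals we use Klartag's isoperimetric inequality \cite{Kla}, in the following form. If $Z$ has a log-concave density $g$ with covariance at most $\sigma^2I$, and $\phi$ is $1$-Lipschitz, then
$\EE\exp\bigl(|\phi(Z)-\EE\phi(Z)|/(C\sigma\sqrt{\log d})\bigr)\le2$.
By the variational formula for relative entropy, the Wasserstein distance from $g$ to any density $g'$ satisfies
$$W_1(g',g)\,\le\,C\sigma\sqrt{\log d}\,\bigl(D(g'\|g)+1\bigr).$$
The covariance of $\hat f$ is at most the sample covariance. So, with probability tending to one, this bound applies with a constant $\sigma$ to both $\hat f$ and $p_\alpha^{\otimes d}$. The equality case of (\ref{eq:BD}) shows that $W_1(\hat f,p_\alpha^{\otimes d})=O(\log^{3/2}d)$ in probability.

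Form $\lfloor d/k\rfloor$ disjoint blocks of $k$ coordinates. The $W_1$-distances between the corresponding marginals sum to at most $\sqrt d\,W_1(\hat f,p_\alpha^{\otimes d})$, so their average tends to zero in probability. They are identically distributed, so the first one tends to zero as well. For log-concave densities on $\RR^k$, convergence in $W_1$ implies convergence in total variation \cite[Theorem 2.15]{DSS}.
\end{proof}

\begin{example}
Let $p=N(0,1)$. In a feasible pair, $\alpha\ge I(X;Y)\ge-\frac12\log\EE(X-Y)^2$. Hence $\EE Y^2=1-\EE(X-Y)^2\le1-e^{-2\alpha}$. A jointly Gaussian pair attains this variance, and Gaussians maximize entropy for given variance. So $p_\alpha=N(0,1-e^{-2\alpha})$. The case $\alpha=\log2$ is Example \ref{ex:intro}.
\end{example}

\section{Shrinkage and Consistency}

In this section we ask when $\hat f$ is close to $f$. We begin with densities that are {\em elliptical}, that is, affine images of rotation invariant ones. For these the deterministic equivalent is explicit, with the full precision of Theorem \ref{thm:main}.

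\begin{theorem}\label{thm:elliptical}
Let $f$ be an elliptical log-concave density with mean $\mu$. Let $g$ be the density of $\mu+\sqrt{1-n^{-2/d}}\,(X_1-\mu)$. Then
$$\EE\,\bigl|h(\hat f)-h(g)\bigr|+\EE\min\{B(\hat f,g),d\}\,\le\,C\eps .$$
\end{theorem}

\begin{proof}
We may assume $f(x)=e^{-V(|x|)}$, where $V$ is convex and nondecreasing. Define $a(R)=\sqrt{1-e^{-2R/d}}$ and $\Gamma(R)=d\log a(R)$. With $\ell=\log n$, we have $h(g)=h(f)+\Gamma(\ell)$. Put
$$R_-=\ell-60\log d\qquad\hbox{and}\qquad R_+=\tfrac d{d-1}(\ell+3\log d).$$
Since $\Gamma'(R)=1/(e^{2R/d}-1)$ and $R_-\ge0.8\,\ell$, we have
\begin{equation}\label{eq:Gamma}
\Gamma(R_+)-\Gamma(R_-)\,\le\,\frac{2\ell/d+66\log d}{e^{1.6\,\ell/d}-1}\,\le\,C\eps .
\end{equation}
For $0\le t<1$, the normalized area $\sigma(t)$ of the spherical cap $\{\theta\in S^{d-1}:\theta_1\ge t\}$ satisfies
\begin{equation}\label{eq:cap}
(1-t^2)^{d/2}/(2d)\,\le\,\sigma(t)\,\le\,(1-t^2)^{(d-1)/2}.
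\end{equation}
To see this, compare the cap with its base, and with the sphere that has the same center and radius as the base.

\smallskip\noindent
{\em Upper bound on $F(\ell)$.}
Let $(Y,X)$ be a pair of rate $\ell$ with $X\preceq P$. Put $t=a(R_+)$ and $m=\int|x|\,dP$. By (\ref{eq:cap}), $n\sigma(t)\le d^{-3}$. For a unit vector $v$ we have $X\cdot v\le t|X|+|X|\mathbf 1\{X\cdot v>t|X|\}$. We take $v=Y/|Y|$, condition on $Y$, and apply (\ref{eq:rate}) to the last term. This gives
$$|Y|\,\le\,t\,\EE\bigl[\,|X|\bigm|Y\bigr]+d^{-3}m .$$
Both $\EE V(|X|)$ and $V(m)$ are at most $h(f)$. By convexity, $Y'=Y/(t+d^{-3})$ satisfies $h(Y')\le\EE V(|Y'|)\le h(f)$. As $t\ge1/d$, we conclude that
\begin{equation}\label{eq:Fup}
F(\ell)\,\le\,h(f)+\Gamma(R_+)+1/d .
\end{equation}

\noindent
{\em A nearly optimal pair.}
The radius $\rho=|X_1|$ has a log-concave density on $\RR$. Apply Lemma \ref{lem:dilate}(b) to it, in dimension one, with $\delta=1/d$ and $t=6\log d$. We obtain a martingale pair $(\rho',\rho'')$ of rate $8\log d$ relative to the law of $\rho$, with $\rho''\preceq\rho$ and $h(\rho')\ge h(\rho)-C/d$.

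Independently, let $\omega$ be uniform on the sphere. Given $\omega$, draw $\theta$ from a mixture of the uniform laws on the sphere and on the cap $\{\theta\cdot\omega\ge a(R_-)\}$. We choose the mixing weight so that $\EE[\theta\mid\omega]=a(R_-)\,\omega$. Then
$$Y=a(R_-)\,\rho'\omega\qquad\hbox{and}\qquad X=\rho''\theta$$
form a martingale pair with $X\preceq P$. By (\ref{eq:cap}), its rate is at most $8\log d+R_-+\log(2d)\le\ell-s$.

In polar coordinates, $h(\rho'\omega)=h(\rho')+(d-1)\EE\log\rho'+\log|S^{d-1}|$. The same formula with $\rho$ gives $h(f)$. Since $\rho'\preceq\rho$, we have $\EE\log\rho'\ge\EE\log\rho$. So the density $q$ of $Y$ satisfies
$$h(q)\,\ge\,h(f)+\Gamma(R_-)-C/d .$$
Moreover $q\preceq g$, because $\rho'\omega\preceq P$ and $a(R_-)\le a(\ell)$. Hence $D(q\|g)\le h(g)-h(q)$. By (\ref{eq:Gamma}) and (\ref{eq:Fup}), the nonnegative numbers $h(g)-h(q)$ and $F(\ell)-h(q)$ are at most $C\eps$. Proposition \ref{prop:lower} completes the proof.
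\end{proof}

\begin{corollary}\label{cor:profile}
Let $d\to\infty$ and $0\le\lambda<\infty$, and let $\Phi$ be the standard normal distribution function. The following limits hold in probability.
\begin{enumerate}
\item[(a)] If $f$ is Gaussian and $\sqrt d\,n^{-2/d}\to\lambda$, then $\TV(\hat f,f)\to2\Phi(\lambda/\sqrt8)-1$.
\item[(b)] If $f$ is uniform on an ellipsoid and $d\,n^{-2/d}\to\lambda$, then $\TV(\hat f,f)\to1-e^{-\lambda/2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases $\eps\to0$, so it remains to compute $\lim\TV(g,f)$. In (a), take $f=N(0,I)$. The likelihood ratio is monotone in $(|x|^2-d)/\sqrt{2d}$, and this statistic tends to $N(0,1)$ under $f$ and to $N(-\lambda/\sqrt2,1)$ under $g$. In (b), $\TV(g,f)=1-(1-n^{-2/d})^{d/2}$.
\end{proof}

The limit in (b) is the fraction of the volume that the convex hull misses, as computed by Bonnet, Kabluchko and Turchi \cite{BKT}. The ball also shows that the logarithm in Theorem \ref{thm:elliptical} cannot be removed.

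\begin{example}
Let $f$ be uniform on the unit ball, and suppose that $\kappa=n^{-2/d}$ converges to a number in $(0,1)$. A point $y$ lies in the convex hull $K$ of the sample only if $X_i\cdot y\ge|y|^2$ for some $i$. This has probability at most $n(1-|y|^2)^{d/2}/(|y|\sqrt d)$, which is $O(d^{-1/4})$ when $|y|^2\ge1-\kappa\,d^{1/(2d)}$. The remaining points have $g$-measure at most $d^{-\kappa/4}$. Since $e^{-2B(\hat f,g)}\le\int_Kg$, we get $B(\hat f,g)\ge\frac\kappa{10}\log d$ with probability tending to one.
\end{example}

We now show that no log-concave density has a lower threshold than the Gaussian. This cannot be explained by the support of $\hat f$ alone: for the cube, exponentially many points already fill almost all of the volume \cite{DFM}.

\begin{theorem}\label{thm:singular}
Let $d\to\infty$ and $n>d$, with $n^{2/d}=o(\sqrt d)$. For every sequence of log-concave densities $f$ on $\RR^d$, we have $\TV(\hat f,f)\to1$ in probability.
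\end{theorem}

The proof uses three theorems on isotropic log-concave densities $f$. The slicing theorem of Klartag and Lehec \cite{KL1} states that $\|f\|_\infty\le C^d$. Their thin-shell theorem \cite{KL2} states that $\mathrm{Var}\,|X_1|^2\le Cd$. Finally, for $n>d$, the sample covariance is at most $CI$ with probability tending to one \cite{ALPT}. The thin-shell bound extends to centered log-concave vectors $Z$ with covariance at most $CI$. Indeed, add an independent centered Gaussian $N$ that makes the covariance equal to $CI$, and note that $\EE[|Z+N|^2\mid Z]-|Z|^2$ is constant.

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Let $f$ be isotropic, let $\bar X$ be the sample mean, and put $\Lambda=\sqrt d\,n^{-2/d}$, so that $\Lambda\to\infty$. With probability tending to one, the sample covariance is at most $CI$, and by Chebyshev's inequality also $\int|x|^2dP_n\le d+\sqrt d$ and $|\bar X|\le\sqrt\Lambda$. Fix such a sample and fix $\eta>0$. We suppose that $\int\min(\hat f,f)\ge\eta$, and we derive a contradiction for large $d$.

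Let $A$ be the union of the balls of radius $c\sqrt d\,n^{-1/d}$ around the sample points. Its volume is at most $(2\pi ec^2)^{d/2}$. By the slicing theorem, $P(A)\le2^{-d}$ if $c$ is a small enough constant. So $\hat f$ gives mass at least $\eta/2$ to the complement of $A$. Take a martingale pair with $Y\sim\hat f$ and $X\sim P_n$. Then $\EE|X-Y|^2\ge\frac12\eta c^2\Lambda\sqrt d$. For large $d$, and with $\beta=\eta c^2/32$, this implies
$$\EE|Y-\bar X|^2\,=\,\EE|X-\bar X|^2-\EE|X-Y|^2\,\le\,d-8\beta\Lambda\sqrt d .$$
The vector $Y-\bar X$ is centered and log-concave, with covariance at most $CI$. By the thin-shell bound, $|Y-\bar X|^2\le d-4\beta\Lambda\sqrt d$ outside a set of $\hat f$-measure $C(\beta\Lambda)^{-2}$. Outside that set, $|Y|\le\sqrt d-2\beta\Lambda+\sqrt\Lambda\le\sqrt d-\beta\Lambda$.

On the other hand, the thin-shell bound for $f$ shows that the ball of radius $\sqrt d-\beta\Lambda$ has $P$-measure at most $C(\beta\Lambda)^{-2}$. Hence $\eta\le C(\beta\Lambda)^{-2}$, which is false for large $d$.
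\end{proof}

Together with Corollary \ref{cor:profile}(a), this shows that the MLE of a Gaussian sample is consistent in total variation if and only if $n^{2/d}/\sqrt d\to\infty$. We conclude with two questions.

\begin{problem}
Is the condition $n^{2/d}/\sqrt d\to\infty$ sufficient for consistency at every product density $p^{\otimes d}$? If so, determine the shape of the transition in terms of $p$.
\end{problem}

Our results describe the density $\hat f$, but not the regular subdivision on which its logarithm is piecewise linear. That subdivision is trivial for $n=d+2$, by \cite[Theorem 5.1]{RSU}.

\begin{problem}
For Gaussian samples in high dimensions, up to which $n$ is the optimal subdivision trivial with high probability? How many cells does it have when $n=\lceil e^{\alpha d}\rceil$?
\end{problem}

\end{document}
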